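\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\rist}{\operatorname{rist}}
\newcommand{\link}{\mathrm{link}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ol}{\overline}

\begin{document}
\title[Finite axiomatizability for locally moving groups]{Finite axiomatizability for branch groups and other locally moving groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated group is quasi-finitely axiomatizable (QFA) if one first-order sentence distinguishes it from all other finitely generated groups. We show that the first Grigorchuk group is QFA, so a QFA group can be periodic and of intermediate growth. More generally, a finitely generated group with a locally moving, topologically transitive action is bi-interpretable with arithmetic enriched by its word problem, and we determine exactly when it is QFA. The closure of a weakly branch automaton group is finitely axiomatizable among profinite groups. Examples show that the hypotheses are needed.
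\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A first-order sentence speaks about boundedly many elements of a group at a time. It cannot say that every element has finite order, or that every element is a product of given generators. Even so, a single sentence sometimes identifies a group completely, once it is agreed that only finitely generated groups are under discussion.

Following Nies \cite{N1}, an infinite finitely generated (f.g.) group $G$ is \emph{QFA} if it satisfies a sentence whose f.g.\ models are all isomorphic to $G$. It is \emph{first-order rigid} \cite{ALM} if every f.g.\ group elementarily equivalent to $G$ is isomorphic to $G$. It is \emph{prime} (the prime model of its theory) exactly when the $\Aut(G)$-orbit of a generating tuple is definable without parameters; see \cite{OS}. The known QFA groups include many nilpotent and polycyclic groups \cite{OS,L1}, various metabelian groups \cite{N1,Kh}, Thompson's groups $F$ and $T$ \cite{L2}, and many Chevalley groups \cite{ST}. Surveys are given in \cite{N2,KMS}.

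All these examples have elements of infinite order, and have polynomial or exponential growth. As far as we know, it has been open whether an infinite \emph{periodic} group, or a group of \emph{intermediate growth}, can be QFA or even first-order rigid. We settle both questions with the most familiar candidate.

\begin{theorem}\label{grig}
The first Grigorchuk group is QFA, and is bi-interpretable with arithmetic. Its profinite completion is determined among all profinite groups by a single sentence.
\end{theorem}

The plan of attack comes from the work of Nies, Segal and Tent \cite{NST} on profinite groups. One finds a formula saying that a tuple generates the group, and adds a formula saying which relations the tuple satisfies. In their setting generation can be read off in a definable finite quotient, or else the group is bi-interpretable with a ring that is already under control. The Grigorchuk group is not finitely presented and comes with no evident ring. We obtain both formulae from its action on a space, by an argument that applies to a much larger class of groups.

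\subsection{Locally moving groups and their theories}

Let $G$ act faithfully by homeomorphisms on a non-empty Hausdorff space $X$. For $V\subseteq X$, write $G_V$ for the subgroup fixing $X\smallsetminus V$ pointwise. The group $G$ is \emph{locally moving} if $G_V\neq1$ for every non-empty open $V$. A subgroup $\Gamma\leq G$ is \emph{topologically transitive} if, for all non-empty open $V$ and $V'$, some $\gamma\in\Gamma$ has $\gamma V\cap V'\neq\emptyset$.

Both properties hold for the Higman--Thompson and Brin--Thompson groups, and for topological full groups of minimal Cantor systems and their derived groups. They also hold for \emph{weakly branch} groups, acting on the boundary of the tree. These are the groups of automorphisms of an infinite, locally finite rooted tree that are transitive on each level, and in which the subgroup $\rist(v)$ of elements supported below $v$ is non-trivial for each vertex $v$. See \cite{BGS}.

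The first-order study of such groups begins with Rubin \cite{R}, who recovered supports of elements from the group structure. Wilson \cite{W} interpreted the structure graph of a branch group in the group. Alt\i nel and Muranov \cite{AM} interpreted arithmetic in Thompson's groups, and Lasserre \cite{L2} proved bi-interpretability for $F$ and $T$.

The closest earlier work is by Koberda and de la Nuez Gonz\'alez \cite{KN}, following \cite{KKN}. They treat groups of homeomorphisms of a compact connected manifold that locally approximate the full homeomorphism group. For these they interpret arithmetic and define membership of f.g.\ subgroups. They deduce that many f.g.\ groups of this kind are prime and, under further conditions, are determined by their theories among finitely presented groups. Our results need no manifold and no approximation hypothesis, and the comparison is with all f.g.\ groups.

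\subsection{An obstruction to finite axiomatizability}

List the group words in $d$ variables effectively as $w_0,w_1,\ldots$ (a particular list is fixed in \S\ref{arith}). The \emph{word problem} of a generating tuple $\ol a$ is
\[
W=\{n\in\N\mid w_n(\ol a)=1\}.
\]
A subset of $\N$ is an \emph{arithmetical singleton} if it is the only solution of some formula of first-order arithmetic with one extra unary predicate. Every arithmetical set is one, and in particular every recursively enumerable set. The word problem of a QFA group is always an arithmetical singleton (Corollary \ref{single}; compare \cite{MN}). For our groups this turns out to be the only obstruction.

\subsection{Bi-interpretation}

The main technical result does not require $G$ itself to be finitely generated.

\begin{theorem}\label{eval}
Let $G$ be a locally moving group, and suppose that $a_1,\ldots,a_d$ generate a topologically transitive subgroup. Then $G$ interprets $(\N,+,\cdot)$ with parameters $\ol a$, in such a way that for each $k$ the map
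\[
(n,g_1,\ldots,g_k)\longmapsto w_n(g_1,\ldots,g_k)
\]
is definable. The formulae involved depend only on $d$ and $k$.
\end{theorem}

In particular, the relation $g\in\langle g_1,\ldots,g_k\rangle$ is definable. From this we deduce

\begin{theorem}\label{main}
Let $G$ be a f.g.\ locally moving, topologically transitive group, with word problem $W$.

\emph{(i)} $G$ is bi-interpretable, with parameters, with $(\N,+,\cdot,W)$.

\emph{(ii)} $G$ is QFA if and only if $W$ is an arithmetical singleton. In particular, $G$ is QFA if it is recursively presented.

\emph{(iii)} $G$ is first-order rigid if and only if it is prime.
\end{theorem}

Thus every f.g.\ weakly branch group with soluble word problem is QFA and prime. We also obtain an infinite simple amenable QFA group (\S\ref{examples}), and a first-order counterpart of the Boone--Higman theorem:

\begin{corollary}\label{embed}
A f.g.\ group embeds in a simple QFA group if and only if its word problem is hyperarithmetical.
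\end{corollary}

\subsection{Profinite groups}

A profinite group is \emph{FA} \cite{NST} if one sentence determines it, up to topological isomorphism, among all profinite groups. For a topologically f.g.\ profinite group the complete theory always does so \cite{JL}. The FA groups found in \cite{NST,ST,S} are soluble, or are built from linear groups over profinite rings. The next result supplies examples of a different kind.

\begin{theorem}\label{prof}
Let $G$ be a closed weakly branch group of automorphisms of a rooted tree, topologically generated by $a_1,\ldots,a_d$. Suppose that the set
\[
E=\{(n,i)\mid w_i(\ol a)\text{ fixes every vertex of level }n\}
\]
is arithmetical. Then $G$ is FA.
\end{theorem}

The set $E$ is computable when the $a_i$ are given by finite automata. No presentation of $G$ is needed, and $G$ is not assumed to be pro-$p$.

\subsection{Some problems}

Oger and Sabbagh \cite{OS} raised the question whether every QFA group is prime. Theorem \ref{main} gives a positive answer for our groups only. It also leaves the following open.

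\medskip\noindent\textbf{Problem 1.} Is every one of Grigorchuk's groups $G_\omega$ \cite{G} first-order rigid?

\medskip\noindent\textbf{Problem 2.} Let $\Gamma$ be a f.g.\ branch automaton group without the congruence subgroup property. Is the profinite completion of $\Gamma$ FA?

\subsection{Organization of the paper}

Section \ref{supports} recalls why supports are definable. Section \ref{relations} contains the central construction, a formula whose instances include all finite relations on a f.g.\ subgroup. In Section \ref{bisec} we single out the finite instances, interpret arithmetic, and prove the results on abstract groups. Profinite groups are treated in Section \ref{profsec}. Section \ref{negsec} shows what goes wrong when hypotheses are omitted, and Section \ref{list} is an index of formulae.

\section{Definable supports}\label{supports}

Groups act on the left, $[x,y]=xyx^{-1}y^{-1}$, and $\mathrm C(S)$ denotes the centralizer of $S$. Throughout this section $G$ is locally moving on $X$. Note that $X$ then has no isolated points. Nothing here is new, but the proofs are short enough to include.

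We first improve the space, using an argument of Frol\'{\i}k.

\begin{lemma}\label{stone}
$G$ has a locally moving action on a Hausdorff space $\widetilde X$ in which the fixed-point set of every element is open. Every subgroup that is topologically transitive on $X$ is topologically transitive on $\widetilde X$.
\end{lemma}

\begin{proof}
Let $\widetilde X$ be the Stone space of the complete Boolean algebra $\mathfrak B$ of regular open subsets of $X$. We identify $\mathfrak B$ with the algebra of clopen subsets of $\widetilde X$. The claim about transitivity is then clear.

If $g\neq1$, then $g$ moves some non-empty open subset of $X$ off itself, and hence also the interior of its closure. So the action on $\widetilde X$ is faithful. If $V\in\mathfrak B$ and $g\in G_V$, then $g$ fixes each member of $\mathfrak B$ disjoint from $V$, so it fixes every point of $\widetilde X\smallsetminus V$. So the action is locally moving.

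Given $g$, use Zorn's lemma to choose $V\in\mathfrak B$ maximal subject to $V\cap gV=\emptyset$. Every point of the clopen set $U=g^{-1}V\cup V\cup gV\subseteq\widetilde X$ is moved by $g$. If a point outside $U$ were moved, it would have a clopen neighbourhood $V'$ disjoint from $U$ and from $gV'$. Then $V\cup V'$ would contradict maximality. Hence the fixed-point set of $g$ is $\widetilde X\smallsetminus U$.
\end{proof}

From now until the end of \S\ref{arith} we \emph{assume that all fixed-point sets are open}. The sets
\[
\supp(g)=\{x\in X\mid gx\neq x\}\qquad(g\in G)
\]
are therefore clopen, and we call them \emph{supports}. Three facts will be used constantly:
\begin{itemize}
\item every non-empty open set contains a non-empty support;
\item a translate of a support is a support, as $h\supp(g)=\supp(hgh^{-1})$;
\item a union of finitely many pairwise disjoint supports is a support, namely that of the product of the corresponding elements.
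\end{itemize}

\begin{lemma}\label{local}
Let $V$ be a non-empty open set.

\emph{(i)} $G_V$ has trivial centre.

\emph{(ii)} For each $n$ there exist $r\in G_V$ and a non-empty support $A\subseteq V$ such that $A,rA,\ldots,r^nA$ are pairwise disjoint.
\end{lemma}

\begin{proof}
(i) If $1\neq u\in G_V$, choose a non-empty open $V'\subseteq V$ with $uV'\cap V'=\emptyset$. Then $u$ commutes with no non-trivial element of $G_{V'}$. (This argument does not need open fixed-point sets.)

(ii) It is enough to show that the orbits in $V$ of cyclic subgroups of $G_V$ do not have bounded length. Suppose they do, and let the orbit of $x$ under $r$ have the greatest length $m$. Choose an open $U$ with $x\in U\subseteq V$ such that $U,rU,\ldots,r^{m-1}U$ are pairwise disjoint and $r^m$ is trivial on $U$. Take $u\in G_U$ and $y\in U$ with $uy\neq y$. Then $(ru)^iy=r^iuy$ for $1\leq i\leq m$. This point lies outside $U$ for $i<m$, and equals $uy$ for $i=m$. So the orbit of $y$ under $ru$ has length greater than $m$, a contradiction.
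\end{proof}

The next result is due to Rubin \cite{R}. The formula and its proof are those of Belk, Elliott and Matucci \cite{BEM}.

\begin{lemma}\label{rubin}
There is a formula without parameters, independent of $G$, which expresses that $\supp(h)\subseteq\supp(f)$.
\end{lemma}

\begin{proof}
Say that $g$ \emph{avoids} $f$ if, whenever $[f,u]\neq1$, there exist $f_1,f_2\in\mathrm C(g)$ with
\[
1\neq[f_1,[f_2,u]]\in\mathrm C(g).
\]

\emph{Claim 1. If $\supp(f)\cap\supp(g)=\emptyset$ then $g$ avoids $f$.} If $[f,u]\neq1$, there is a non-empty open $V\subseteq\supp(f)$ with $uV\cap V=\emptyset$. Take non-commuting $f_1,f_2\in G_V$. Then $[f_1,[f_2,u]]=[f_1,f_2]$, and $G_V\leq\mathrm C(g)$.

\emph{Claim 2. If $g$ avoids $f$ then $\supp(f)\cap\supp(g^{12})=\emptyset$.} A point in the intersection has an open neighbourhood $V$ such that $fV\cap V=\emptyset$ and $V,gV,\ldots,g^4V$ are pairwise disjoint. Take $1\neq u\in G_V$, so that $[f,u]\neq1$, and let $c=[f_1,[f_2,u]]$ be as in the definition. Then $\supp(c)$ is non-empty, $g$-invariant, and contained in $V\cup f_1V\cup f_2V\cup f_1f_2V$. For $y\in\supp(c)$, there are $0\leq i<j\leq4$ such that $g^iy$ and $g^jy$ lie in the same one of these four sets. As $f_1$ and $f_2$ commute with $g$, this gives $g^{j-i}V\cap V\neq\emptyset$, a contradiction.

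We conclude that $\supp(h)\subseteq\supp(f)$ if and only if $h$ commutes with $g^{12}$ for every $g$ that avoids $f$. Necessity follows from Claim 2. For sufficiency, suppose that $h$ moves a point outside $\supp(f)$. Choose a non-empty open $V$ disjoint from $\supp(f)$ and from $hV$, and use Lemma \ref{local}(ii) to find $g\in G_V$ with $g^{12}\neq1$. Then $g$ avoids $f$ by Claim 1, and $[h,g^{12}]\neq1$.
\end{proof}

Two supports are disjoint exactly when they contain no common non-empty support. Likewise, an intersection of supports and complements of supports is open, so it is empty exactly when it contains no non-empty support. It follows that \emph{every inclusion between Boolean combinations of translates of supports is first-order}. So is the statement that $f$ and $g$ agree on such a combination, since this says that it misses $\supp(f^{-1}g)$. We may therefore use variables and parameters for supports in our formulae. Each of them stands for a group element with that support.

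\section{Finite relations}\label{relations}

In this section $G$ is locally moving and topologically transitive. Fix elements $a_0=1,a_1,\ldots,a_m$ of $G$, called \emph{letters}, that form a set closed under inversion. Let $\Gamma$ be the subgroup they generate. All formulae have the letters as parameters, and otherwise depend only on $m$ and on the arities.

\subsection{Labelled towers}\label{towers}

A \emph{labelled tower} of height $n\geq1$ is a tuple
\[
\tau=(t,B,D,L_0,\ldots,L_m),
\]
where $t\in G$ and the remaining entries are supports, such that
\begin{itemize}
\item $B,tB,\ldots,t^nB$ are pairwise disjoint, and $D=t^nB$;
\item $L_0,\ldots,L_m$ are pairwise disjoint, with union $B\cup tB\cup\ldots\cup t^{n-1}B$.
\end{itemize}
A point $y\in B$ has \emph{labels} $d_1,\ldots,d_n$, defined by $t^{j-1}y\in L_{d_j}$, and \emph{value}
\[
v(y)=a_{d_n}\cdots a_{d_1}\in\Gamma .
\]
The labels are locally constant functions of $y$. We do not assert that being a labelled tower is a first-order property.

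\begin{proposition}\label{value}
There is a formula $\val(Z,g;\tau)$ such that, for every labelled tower $\tau$, every non-empty support $Z\subseteq B$ and every $g\in G$,
\[
G\models\val(Z,g;\tau)\ \Longleftrightarrow\ v(y)=g\text{ for all }y\in Z .
\]
\end{proposition}

The idea is to move one small set up the tower while a second small set, placed anywhere in $X$, is moved by the successive letters. An auxiliary relation keeps the two in step. The second set may return to a place it has already visited, so we record the time by a mark in one of $n+1$ disjoint parts of it.

\begin{proof}
Let $\ol c=(f,f',S,S_0,S_1,S_*,S_0',S_*')$ consist of two group elements and six supports. For supports $Y$ and $Y'$, let $\link(Y,Y';\ol c)$ say that
\begin{equation}\label{strand}
Y\subseteq S,\qquad f(Y\smallsetminus S_1)=Y\smallsetminus S_0,
\end{equation}
and that there exists $h\in G$ with $Y'=hY$ and
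\begin{equation}\label{compat}
hf=f'h\text{ on }Y\smallsetminus S_1,\qquad h(Y\cap S_0)\subseteq S_0',\qquad h(Y\cap S_*)\subseteq S_*' .
\end{equation}
Let $\val(Z,g;\tau)$ say: for all non-empty supports $Z_1\subseteq Z$ and $O$ there exists $\ol c$ such that the relation $\link=\link(-,-;\ol c)$ has the following properties.
\begin{enumerate}
\item[(a)] $\link(Y,Y')$ holds for some non-empty $Y\subseteq Z_1$ and $Y'\subseteq O$.
\item[(b)] For $0\leq d\leq m$: if $\link(Y,Y')$ and $Y\subseteq L_d$, then $\link(tY,a_dY')$.
\item[(c)] If $\link(Y,Y')$ and $Y\subseteq D$, then $Y'\subseteq gO$.
\end{enumerate}
By Section \ref{supports}, this is first-order.

\medskip\noindent\textbf{Claim 1.} \emph{If $\val(Z,g;\tau)$ holds then $v(y)=g$ for all $y\in Z$.}\medskip

Suppose that $w=v(y)\neq g$. Choose a non-empty support $Z_1\subseteq Z$ whose points all have the same labels as $y$. Choose a non-empty support $O$ with $wO\cap gO=\emptyset$. Take the corresponding $\ol c$, and $Y,Y'$ as in (a). Applying (b) $n$ times gives $\link(t^nY,wY')$. Then (c) gives $wY'\subseteq gO$. This is impossible, because $wY'$ is a non-empty subset of $wO$.

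\medskip\noindent\textbf{Claim 2.} \emph{If $v(y)=g$ for all $y\in Z$ then $\val(Z,g;\tau)$ holds.}\medskip

Let $Z_1$ and $O$ be given. By topological transitivity there exist $x_0\in Z_1$ and $q_0\in G$ with $q_0x_0\in O$. Let $d_1,\ldots,d_n$ be the labels of $x_0$, and put
\[
q_j=a_{d_j}\cdots a_{d_1}q_0\qquad(1\leq j\leq n),
\]
so that $q_n=gq_0$. Choose an open neighbourhood $V\subseteq Z_1$ of $x_0$ on which the labels are constant, with $q_0V\subseteq O$, and so small that for all $i,j$
\begin{equation}\label{dichot}
q_iV\cap q_jV=\emptyset\quad\text{or}\quad q_i=q_j\text{ on }V .
\end{equation}
This is possible because $X$ is Hausdorff and the fixed-point set of $q_i^{-1}q_j$ is open.

By Lemma \ref{local}(ii), choose $r\in G_V$ and a non-empty support $A\subseteq V$ with $A,rA,\ldots,r^nA$ pairwise disjoint. Let $f$ be the product of the elements $t^jrt^{-j}$ for $0\leq j\leq n$. Let $f'$ be the product of the elements $q_jrq_j^{-1}$, taking one factor for each of the distinct sets $q_jV$. In each product the factors have disjoint supports. Using (\ref{dichot}) for $f'$, we get
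\[
ft^jx=t^jrx,\qquad f'q_jx=q_jrx\qquad(x\in V,\ 0\leq j\leq n).
\]
With $i$ and $j$ running from $0$ to $n$, put
\begin{gather*}
S=\bigcup_{i,j}t^jr^iA,\qquad S_0=\bigcup_jt^jA,\qquad S_1=\bigcup_jt^jr^nA,\qquad S_*=\bigcup_jt^jr^jA,\\
S_0'=\bigcup_jq_jA,\qquad S_*'=\bigcup_jq_jr^jA .
\end{gather*}
In each union any two terms are equal or disjoint, so these sets are supports. This defines $\ol c$.

For $x\in A$, call $\{t^jr^ix\mid0\leq i\leq n\}$ a \emph{strand of level $j$}. The strands partition $S$, and $f$ moves each point of a strand, except the last, to the next one. So (\ref{strand}) says exactly that $Y$ is a union of strands. For such a $Y$, we claim that (\ref{compat}) is equivalent to the following:
\begin{equation}\label{key}
\begin{gathered}
\text{for each strand }\{t^jr^ix\}_i\subseteq Y\text{ there exists }x'\in A\\
\text{such that }ht^jr^ix=q_jr^ix'\text{ for }0\leq i\leq n.
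\end{gathered}
\end{equation}
It is clear that (\ref{key}) implies (\ref{compat}). Conversely, assume (\ref{compat}) and consider a strand in $Y$. The second condition gives $ht^jx=q_lx'$ for some $l$ and some $x'\in A$. The first then gives $ht^jr^ix=q_lr^ix'$ for all $i\leq n$. By the third, $q_lr^jx'\in q_sr^sA$ for some $s$. Now (\ref{dichot}) shows that $q_l=q_s$ on $V$. Hence $r^jx'\in r^sA$, which forces $s=j$. So $q_l=q_j$ on $V$, and (\ref{key}) follows.

We can now check the three properties. For (a), take $Y=\bigcup_ir^iA$ and $h=q_0$.

For (b), let $h$ witness $\link(Y,Y')$, where $Y\subseteq L_d$. A strand of level $j$ lies in $L_{d_{j+1}}$ if $j<n$, and in $D$ if $j=n$. So every strand in $Y$ has a level $j<n$ with $d_{j+1}=d$, and for such $j$ we have $a_dq_j=q_{j+1}$. Thus $tY$ is a union of strands, and $a_dht^{-1}$ satisfies (\ref{key}) for $tY$. This element maps $tY$ onto $a_dY'$.

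For (c), if $Y\subseteq D$ then every strand in $Y$ has level $n$. By (\ref{key}), $Y'\subseteq q_nV=gq_0V\subseteq gO$.
\end{proof}

\subsection{Coding}\label{coding}

\begin{proposition}\label{code}
For each $k$ there is a formula $\varphi_k(x_1,\ldots,x_k;\ol z)$ such that every finite subset of $\Gamma^k$ is defined in $G$ by $\varphi_k$ for some value of $\ol z$.
\end{proposition}

\begin{proof}
Let $\ol z$ consist of $k$ tuples $\tau_1,\ldots,\tau_k$ with common entries $t,B,D$, and put
\[
\varphi_k(\ol x;\ol z)\equiv\exists Z.\Big(\emptyset\neq Z\subseteq B\ \wedge\ \bigwedge_{l=1}^k\val(Z,x_l;\tau_l)\Big).
\]
Suppose that the given set is $\{(g_{i1},\ldots,g_{ik})\mid1\leq i\leq N\}$. Since $a_0=1$, for some $n\geq1$ we may write each $g_{il}$ as a product of exactly $n$ letters.

By Lemma \ref{local}(ii) there exist $t$ and a non-empty support $A$ with $A,tA,\ldots,t^nA$ pairwise disjoint. As $X$ has no isolated points, $A$ contains pairwise disjoint non-empty supports $B_1,\ldots,B_N$. Let $B$ be their union and $D=t^nB$. To define $\tau_l$, put $t^{j-1}B_i$ into $L_d$ when $a_d$ is the $j$th letter from the right in the chosen expression for $g_{il}$. Then $\tau_l$ is a labelled tower in which every point of $B_i$ has value $g_{il}$. The result follows from Proposition \ref{value}.
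\end{proof}

Call a subset of $G^k$ \emph{coded} if it is defined by $\varphi_k$ for some $\ol z$. Quantification over coded relations of a fixed arity is first-order. We have no control over $\varphi_k$ when $\ol z$ does not consist of towers, so a coded relation might be infinite, or might not lie in $\Gamma^k$.

\section{Bi-interpretation}\label{bisec}

\subsection{Recognizing finite sets}\label{finite}

Keep the notation of Section \ref{relations}, and assume now that $\Gamma$ \emph{is itself topologically transitive}. Observe that
\begin{equation}\label{sparse}
\begin{gathered}
\text{for each finite }F\subseteq G\text{ there are non-empty supports }O,O'\\
\text{with }gO\cap O'=\emptyset\text{ for all }g\in F.
\end{gathered}
\end{equation}
Indeed, take a point $x$ and a point $x'\notin Fx$, and choose $O$ and $O'$ inside small neighbourhoods of them. In particular, $\Gamma$ is infinite.

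\begin{proposition}\label{fin}
The subgroup $\Gamma$ is definable. For each $k$ there is a formula $\mathrm{fin}_k(\ol z)$ which holds exactly when $\varphi_k(-;\ol z)$ defines a finite subset of $\Gamma^k$.
\end{proposition}

\begin{proof}
By a \emph{path} we mean a subset $P$ of $G$ with a coded (reflexive) linear order, such that $1$ is the least element, and each $x\in P$ that is not the greatest has an immediate successor, of the form $a_dx$. Being a path is a first-order condition on the parameters that code the order.

A finite path $P$ consists of products of fewer than $|P|$ letters. An infinite path contains infinitely many elements of $\Gamma$, namely $1$ and its iterated successors. By Proposition \ref{code}, each geodesic starting at $1$ in the Cayley graph of $\Gamma$ and of finite length is a path. So every element of $\Gamma$ lies on a finite path, and there are finite paths of every positive size.

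Say that $g\in G$ is \emph{within reach} of a path $P$ if $g$ lies on some path that is the image of a subset of $P$ under a coded function. If $P$ is finite, only finitely many elements are within reach of $P$. If $P$ is infinite, every $\gamma\in\Gamma$ is within reach: a finite path through $\gamma$ is the image of a finite subset of $P\cap\Gamma$, and the function in question is coded by Proposition \ref{code}.

By (\ref{sparse}) and the transitivity of $\Gamma$, it follows that $P$ is infinite if and only if
\begin{quote}
for all non-empty supports $O,O'$ there exists $g$ within reach of $P$ with $gO\cap O'\neq\emptyset$.
\end{quote}
So finiteness of a path is first-order. The union of the finite paths is $\Gamma$, which is therefore definable. Finally, a coded subset of $\Gamma^k$ is finite exactly when it is the image of a subset of a finite path under a function whose graph is a coded $(k+1)$-ary relation.
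\end{proof}

Thus first-order formulae can quantify over the finite relations on $\Gamma$ of any fixed arity.

\subsection{Interpreting arithmetic}\label{arith}

We now fix the list of words in variables $x_1,\ldots,x_k$. Put $x_0=1$, $x_{k+i}=x_i^{-1}$ for $1\leq i\leq k$, and $\beta=2k+1$. Define
\begin{equation}\label{words}
w_0=1,\qquad w_{\beta n+i}=x_iw_n\qquad(n\in\N,\ 0\leq i<\beta).
\end{equation}
Every element of the free group occurs in this list.

\begin{proof}[Proof of Theorem \ref{eval}]
By Lemma \ref{stone} we may assume that fixed-point sets are open. Apply Proposition \ref{fin} to $\Gamma=\langle\ol a\rangle$, with letters $1$ and $a_i^{\pm1}$.

Represent $n\in\N$ by the parameters that code subsets of $\Gamma$ of size $n$. Two finite subsets have the same size when there is a finite bijection between them. Addition is given by disjoint union. Multiplication is given by the existence of a bijection $P\times P'\to P''$, which is a finite ternary relation. So $(\N,+,\cdot)$ is interpreted in $G$.

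Given $g_1,\ldots,g_k$, the subgroup $\Gamma'=\langle\ol a,\ol g\rangle$ is also topologically transitive. Hence we can quantify over finite relations on $\Gamma'$, by formulae in which $\ol g$ appears as a tuple of variables. As $\Gamma\leq\Gamma'$, we can compare the size of a finite subset of $\Gamma'$ with an interpreted number.

Put $g_0=1$ and $g_{k+i}=g_i^{-1}$. Then $h=w_n(\ol g)$ if and only if there exist a linearly ordered set $y_0<\cdots<y_n$ in $\Gamma'$, and a function $F$ from this set to $\Gamma'$, such that $F(y_0)=1$, $F(y_n)=h$, and
\[
F(y_{\beta j+i})=g_iF(y_j)\qquad\text{whenever }0\leq i<\beta\text{ and }\beta j+i\leq n .
\]
The index of an element of the ordered set is the number of its predecessors, so this condition is first-order. None of the formulae used depends on anything but $d$ and $k$.
\end{proof}

Let $\mathrm{PA}^-$ be the finitely axiomatized theory of the non-negative parts of discretely ordered rings. Each of its models has $\N$ as an initial segment, and each non-zero element has a predecessor.

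For an arbitrary group $H$ and a $d$-tuple $\ol b$ in $H$, we can substitute $\ol b$ for $\ol a$ in the formulae of Theorem \ref{eval}. Let $\mathrm{ar}(\ol b)$ be the formula asserting that
\begin{itemize}
\item the formulae for arithmetic interpret a model $M$ of $\mathrm{PA}^-$;
\item the formula for $n\mapsto w_n(\ol b)$ defines a function $e:M\to H$ which satisfies the recursion (\ref{words}), with $\ol b$ in place of the variables.
\end{itemize}
If $H\models\mathrm{ar}(\ol b)$, then $e(n)=w_n(\ol b)$ for all $n\in\N$. In the next subsection and in Section \ref{profsec} we find further axioms that force $M=\N$.

\subsection{Finitely generated groups}\label{fg}

Let $G$ be as in Theorem \ref{main}, and suppose that it can be generated by $d$ elements. The following proposition makes generation first-order. The argument that rules out non-standard models is essentially Khelif's \cite{Kh}; see also \cite{N2,AKNS}.

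\begin{proposition}\label{gen}
There is a formula $\theta(x_1,\ldots,x_d)$, implying $\mathrm{ar}(\ol x)$, such that

\emph{(i)} every generating $d$-tuple of $G$ satisfies $\theta$;

\emph{(ii)} if $H$ is any f.g.\ group and $H\models\theta(\ol b)$, then $M=\N$ and $H=\langle\ol b\rangle$.
\end{proposition}

\begin{proof}
Let $\ol a$ generate $G$. The word length $\ell(g)$ is the least length of a word $w_n$ with $e(n)=g$. So $\ell:G\to\N$ is definable from $\ol a$, by a formula independent of $\ol a$. It is surjective because $G$ is infinite. Let $\theta$ assert $\mathrm{ar}$, that $e$ is surjective, and that the formula for $\ell$ defines a surjective function onto $M$ with
\[
\ell(gh)\leq\ell(g)+\ell(h),\qquad\ell(g^{-1})=\ell(g).
\]
Then (i) holds.

Suppose that $H=\langle h_1,\ldots,h_s\rangle$ satisfies $\theta(\ol b)$, and choose $c\in M$ greater than all the $\ell(h_i)$. For each $g\in H$ there is then some $j\in\N$ with $\ell(g)\leq jc$. As $\ell$ is surjective, $c^2\leq jc$ for some $j\in\N$, and so $c\leq j$. Hence all values of $\ell$ are standard, that is, $M=\N$. Since $e$ is surjective, $\ol b$ generates $H$.
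\end{proof}

For the converse statements in Theorem \ref{main} we need a standard Baire category argument, valid for all f.g.\ groups.

\begin{lemma}\label{baire}
Let $\ol a$ be a finite generating tuple of a group $K$. Let $\Sigma$ be a set of sentences, true in $K$, whose f.g.\ models are all isomorphic to $K$. Then $\ol a$ satisfies a formula $\phi$ such that every generating tuple of $K$ satisfying $\phi$ lies in the $\Aut(K)$-orbit of $\ol a$.
\end{lemma}

\begin{proof}
Consider the compact metrizable space of complete types $p(\ol x)$ extending $\Sigma$ and the group axioms, where $\ol x$ has the length of $\ol a$. By the Tarski--Vaught test, $p$ is the type of a generating tuple of some model exactly when, for each formula $\exists y\,\psi(\ol x,y)$ in $p$, some $\psi(\ol x,w_n(\ol x))$ is in $p$. These types form a non-empty $G_\delta$ set. It is countable, since they are all realized in $K$. So it has an isolated point: the type of a generating tuple $\ol a'$ of $K$, isolated in this set by a formula $\phi'$.

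Write $\ol a'=\ol u(\ol a)$ and $\ol a=\ol v(\ol a')$ for tuples of words $\ol u$ and $\ol v$. Two generating tuples with the same type differ by an automorphism. So we may take $\phi(\ol x)$ to be $\phi'(\ol u(\ol x))\wedge\ol x=\ol v(\ol u(\ol x))$.
\end{proof}

\begin{corollary}\label{single}
The word problem of a QFA group is an arithmetical singleton.
\end{corollary}

\begin{proof}
Apply the lemma with $\Sigma=\{\sigma\}$, where $\sigma$ is a sentence describing the group. The word problem of $\ol a$ is the only subset of $\N$ that is the word problem of a generating tuple satisfying $\sigma\wedge\phi$ in some group. This is an arithmetical condition on the subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ol a$ generate $G$ and have word problem $W$.

(i) By Theorem \ref{eval}, $G$ interprets $(\N,+,\cdot)$, and the surjection $e:\N\to G$ is definable. So $W=e^{-1}(1)$ is definable too. The pull-backs along $e$ of equality and of multiplication are computable from $W$. Thus $e$ is an interpretation of $G$ in $(\N,+,\cdot,W)$.

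The isomorphism between $G$ and its doubly interpreted copy is given by $e$, so it is definable in $G$. In the other direction, consider the relation `$(e(n_1),\ldots,e(n_s))$ represents the number $n$'. Representing zero, and representing consecutive numbers, are definable in $G$, so their pull-backs are arithmetical in $W$. The relation in question is obtained from these by recursion on $n$, so it too is arithmetical in $W$.

(ii) One direction is Corollary \ref{single}. Suppose that $W$ is the only solution of the arithmetical formula $\psi$. Translate $\psi$ into a formula $\psi^*(\ol x)$ of group theory, using the interpretation of arithmetic and reading the extra predicate as $e(n)=1$. Then $G$ satisfies
\[
\exists\ol x.\,\big(\theta(\ol x)\wedge\psi^*(\ol x)\big).
\]
Suppose that $\ol b$ witnesses this sentence in a f.g.\ group $H$. By Proposition \ref{gen}, $\ol b$ generates $H$ and the word problem of $\ol b$ satisfies $\psi$. This word problem is therefore $W$, and $H\cong G$.

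(iii) If $G$ is first-order rigid, apply Lemma \ref{baire} to the theory of $G$. By Proposition \ref{gen}, $\phi\wedge\theta$ defines the orbit of $\ol a$, so $G$ is prime.

Conversely, suppose that $\phi$ defines this orbit. Then $G$ satisfies $\exists\ol x.\phi$ and $\forall\ol x.(\phi\to\theta)$. For each $n$ it also satisfies $\forall\ol x.(\phi\to w_n(\ol x)=1)$ or $\forall\ol x.(\phi\to w_n(\ol x)\neq1)$, according as $n\in W$ or not. So any f.g.\ group elementarily equivalent to $G$ has a generating tuple with word problem $W$.
\end{proof}

\subsection{Some worked examples}\label{examples}

The first Grigorchuk group is a f.g.\ branch $2$-group of intermediate growth, with soluble word problem \cite{G,BGS}. Theorem \ref{main} therefore proves the first sentence of Theorem \ref{grig}. It applies equally to the Gupta--Sidki $p$-groups \cite{BGS}, so there is a QFA $p$-group for every prime $p$.

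Next, let $G$ be the derived group of the topological full group of an infinite minimal subshift. It is f.g.\ and simple by \cite{Ma}, and amenable by \cite{JM}. It contains the $3$-cycles on any three disjoint translates of a clopen set, so it is locally moving and topologically transitive. An element is trivial exactly when the power of the shift that it applies is zero on every sufficiently long legal block. Hence the word problem is soluble when the set of legal blocks is computable, as it is for the Fibonacci subshift. In that case $G$ is QFA.

\begin{proof}[Proof of Corollary \ref{embed}]
Morozov and Nies \cite{MN} prove that QFA groups have hyperarithmetical word problems, and that every hyperarithmetical set is Turing reducible to the word problem of some QFA group. The first fact gives necessity.

Let $H$ be f.g.\ with hyperarithmetical word problem. By the second fact, there is a QFA group $K$ such that $L=H\times K$ has word problem Turing equivalent to that of $K$. Let $G$ be the twisted Brin--Thompson group of the regular action of $L$. It acts on the cube $(\{0,1\}^{\N})^L$. Its elements are the homeomorphisms which, on each piece of a finite partition into basic clopen sets, replace prefixes and permute the coordinates by an element of $L$. Belk and Zaremsky \cite{BZ} prove that $G$ is f.g.\ and simple, and contains $L$.

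Any two disjoint basic clopen sets are interchanged by an element of $G$ that fixes all other points. So $G$ is locally moving and topologically transitive. The points with only finitely many non-zero entries form a countable dense invariant set, on which each generator of $G$ acts computably relative to the word problem of $L$. Thus the word problems of $G$ and $K$ are each arithmetical in the other.

The property of being an arithmetical singleton passes between such sets. Indeed, suppose that $U$ is the only solution of $\psi$, and that $U'=\Phi(U)$ and $U=\Psi(U')$ for arithmetical operators $\Phi$ and $\Psi$. Then $U'$ is the only set $Y$ with $\psi(\Psi(Y))$ and $Y=\Phi(\Psi(Y))$. So $G$ is QFA, by Corollary \ref{single} and Theorem \ref{main}(ii).
\end{proof}

\section{Profinite groups}\label{profsec}

Let $G$ and $\ol a$ be as in Theorem \ref{prof}, and put $\Gamma=\langle\ol a\rangle$. Being dense in $G$, the group $\Gamma$ is transitive on each level of the tree. So Theorem \ref{eval} applies to the action of $G$ on the boundary. Taking $k=1$ there, we see that $(t,i)\mapsto t^i$ is definable for $t\in G$ and $i\in\N$.

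Proposition \ref{gen} is of no use now, because a profinite model need not be finitely generated. Compactness takes its place.

\begin{proposition}\label{compact}
There is a formula $\mathrm{st}(\ol x)$, implying $\mathrm{ar}(\ol x)$, such that $G\models\mathrm{st}(\ol a)$, and $M=\N$ whenever $H$ is a profinite group and $H\models\mathrm{st}(\ol b)$.
\end{proposition}

\begin{proof}
Let $\mathrm{st}$ assert $\mathrm{ar}$, that the formula for $t^i$ defines a function $H\times M\to H$, and the following two statements, in which $x_i=t^ix(t^i)^{-1}$ and $z_i=t^iz(t^i)^{-1}$.
\begin{enumerate}
\item[(a)] For every $m\in M$ there exist $t,x,z$ such that, for all distinct $i,j\leq m$,
\[
[x_i,z_i]\neq1,\qquad[x_i,z_j]=[x_i,x_j]=1 .
\]
\item[(b)] For all $t,y,z$ and $m$, the set $\{i\leq m\mid[y,z_i]=1\}$ is empty or has a least element.
\end{enumerate}
Statement (b) is clear in $G$. For (a), use Lemma \ref{local} to choose $t$ and $A$ with $A,tA,\ldots,t^mA$ pairwise disjoint, and then non-commuting $x,z\in G_A$.

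Now let $H$ be a profinite group satisfying $\mathrm{st}(\ol b)$, and suppose that $m\in M$ is non-standard. Take $t,x,z$ as in (a). Let $y$ be a cluster point in $H$ of the sequence
\[
y_n=x_0x_1\cdots x_n\qquad(n\in\N).
\]
If $i$ is standard, then $y_n\in\mathrm C(z_i)x_i$ for all $n\geq i$. This coset is closed, so it contains $y$, and therefore $[y,z_i]\neq1$. If $i\leq m$ is non-standard, then every $y_n$ lies in the closed subgroup $\mathrm C(z_i)$, and therefore $[y,z_i]=1$.

So the set in (b) consists precisely of the non-standard $i\leq m$. It is non-empty and has no least element, a contradiction.
\end{proof}

As in \cite{NST}, we control the topology of a model by means of formulae that define closed subgroups in every profinite group. Fix an arithmetical formula for the set $E$. If $H\models\mathrm{ar}(\ol b)$ and $n\in M$, put
\begin{align*}
\Gamma_n&=\{e(i)\mid M\models E(n,i)\},\\
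N_n&=\big\{g\in H\mid g\text{ normalizes }\mathrm C\big(\{\gamma u\gamma^{-1}\mid\gamma\in\Gamma_n\}\big)\text{ for every }u\in H\big\}.
\end{align*}
These sets are definable uniformly in $n$. When $H$ is profinite, $N_n$ is a closed subgroup, because it is an intersection of normalizers of centralizers.

\begin{lemma}\label{level}
For $(H,\ol b)=(G,\ol a)$, the subgroup $N_n$ is the pointwise stabilizer $\St(n)$ of level $n$ in $G$.
\end{lemma}

\begin{proof}
Here $\Gamma_n=\Gamma\cap\St(n)$, which is dense in the open subgroup $\St(n)$. Clearly $\Gamma_n\leq N_n$, and $N_n$ is closed. So $\St(n)\leq N_n$.

Suppose that $g\in N_n$ moves a vertex $v$ of level $n$. Take $1\neq u\in\rist(v)$. All the $\Gamma_n$-conjugates of $u$ lie in $\rist(v)$, so their common centralizer $C$ contains $\rist(g^{-1}v)$. As $g$ normalizes $C$, it follows that $C$ contains $\rist(v)$. Then $u$ is central in $\rist(v)$, contrary to Lemma \ref{local}(i).
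\end{proof}

\begin{proof}[Proof of Theorem \ref{prof}]
Let $\sigma_G(\ol x)$ assert $\mathrm{st}(\ol x)$ together with the following:
\begin{enumerate}
\item[(a)] the $N_n$ form a descending chain of normal subgroups with trivial intersection;
\item[(b)] for every $n$, each coset of $N_n$ contains some $e(i)$;
\item[(c)] for all $n$ and $i$, we have $e(i)\in N_n$ if and only if $E(n,i)$.
\end{enumerate}
By Proposition \ref{compact} and Lemma \ref{level}, $G\models\sigma_G(\ol a)$.

Suppose that $H$ is profinite and $H\models\sigma_G(\ol b)$. Then $M=\N$ by Proposition \ref{compact}. So $e(i)=w_i(\ol b)$ for all $i$, and the formula for $E$ has its intended meaning. By (b) and (c), the image of $\ol b$ generates $H/N_n$, and satisfies exactly the same relations as the image of $\ol a$ in $G/\St(n)$. We thus obtain compatible isomorphisms $H/N_n\cong G/\St(n)$.

In particular, the closed subgroup $N_n$ has finite index, so it is open. By (a) and compactness, there are topological isomorphisms
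\[
H\cong\varprojlim H/N_n\cong\varprojlim G/\St(n)\cong G .
\]
Hence the sentence $\exists\ol x.\sigma_G(\ol x)$ determines $G$ among profinite groups.
\end{proof}

The first Grigorchuk group is generated by finite automata and has the congruence subgroup property \cite{BGS}. Its profinite completion is therefore its closure in the automorphism group of the binary tree, to which Theorem \ref{prof} applies. This completes the proof of Theorem \ref{grig}.

\section{Some negative results}\label{negsec}

\subsection{The action}

Let $G$ be as in Theorem \ref{main}. The f.g.\ group $G\times G$ is locally moving on two disjoint copies of $X$, but is not topologically transitive. By the Feferman--Vaught theorem \cite[\S6.3]{CK}, each definable subset of $G\times G$ is a finite union of sets of the form $A\times B$. As $G$ is infinite, the diagonal is not definable, although it is a f.g.\ subgroup. So the conclusions of Theorems \ref{eval} and \ref{main}(i) fail without transitivity.

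Transitivity alone is not enough either. The free group of rank $2$ acts faithfully and minimally on its boundary. It is elementarily equivalent to the free group of rank $3$ \cite{Se,KM}, so it is not QFA.

\subsection{Finite generation}

In Theorem \ref{eval} it does not suffice to assume that $G$ itself is topologically transitive. Let $G$ be as in Theorem \ref{main}, and let $\mathfrak B$ be the algebra of regular open subsets of $X$. Form an ultrapower $(G^*,\mathfrak B^*)$ with respect to a non-principal ultrafilter on $\N$. By \L o\'s's theorem, the action of $G^*$ on the Stone space of $\mathfrak B^*$ is faithful, locally moving and topologically transitive. But $G^*$ is $\aleph_1$-saturated, so it has no countably infinite definable subset. In particular, its f.g.\ subgroup $G$ is not definable.

\subsection{Uncountably many branch groups}

Grigorchuk's family $G_\omega$ contains continuum many pairwise non-isomorphic f.g.\ branch $2$-groups \cite{G,BGS}. Only countably many of them can be QFA. So the condition on $W$ in Theorem \ref{main}(ii) is a real restriction, even for periodic branch groups.

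\section{List of formulae}\label{list}

\noindent Inclusions between supports:\qquad\S\ref{supports}\medskip\newline
$\link(Y,Y';\ol c)$,\ \ $\val(Z,g;\tau)$:\qquad\S\ref{towers}\medskip\newline
$\varphi_k(\ol x;\ol z)$:\qquad\S\ref{coding}\medskip\newline
$\mathrm{fin}_k(\ol z)$:\qquad\S\ref{finite}\medskip\newline
$\mathrm{ar}(\ol x)$:\qquad\S\ref{arith}\medskip\newline
$\theta(\ol x)$:\qquad\S\ref{fg}\medskip\newline
$\mathrm{st}(\ol x)$,\ \ $\sigma_G(\ol x)$:\qquad\S\ref{profsec}

\begin{thebibliography}{AKNS}

\bibitem[AM]{AM} T. Alt\i nel and A. Muranov, Interpr\'etation de l'arithm\'etique dans certains groupes de permutations affines par morceaux d'un intervalle, \emph{J. Inst. Math. Jussieu} \textbf{8} (2009), 623--652.

\bibitem[AKNS]{AKNS} M. Aschenbrenner, A. Kh\'elif, E. Naziazeno and T. Scanlon, The logical complexity of finitely generated commutative rings, \emph{Int. Math. Res. Not.} (2020), 112--166.

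\bibitem[ALM]{ALM} N. Avni, A. Lubotzky and C. Meiri, First order rigidity of non-uniform higher rank arithmetic groups, \emph{Invent. Math.} \textbf{217} (2019), 219--240.

\bibitem[BGS]{BGS} L. Bartholdi, R. I. Grigorchuk and Z. \v{S}uni\'{k}, Branch groups, in \emph{Handbook of Algebra}, Vol. 3, North-Holland, 2003, 989--1112.

\bibitem[BEM]{BEM} J. Belk, L. Elliott and F. Matucci, A short proof of Rubin's theorem, \emph{Israel J. Math.} (2025).

\bibitem[BZ]{BZ} J. Belk and M. C. B. Zaremsky, Twisted Brin--Thompson groups, \emph{Geom. Topol.} \textbf{26} (2022), 1189--1223.

\bibitem[CK]{CK} C. C. Chang and H. J. Keisler, \emph{Model Theory}, 3rd ed., North-Holland, 1990.

\bibitem[G]{G} R. I. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{48} (1984), 939--985.

\bibitem[JL]{JL} M. Jarden and A. Lubotzky, Elementary equivalence of profinite groups, \emph{Bull. London Math. Soc.} \textbf{40} (2008), 887--896.

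\bibitem[JM]{JM} K. Juschenko and N. Monod, Cantor systems, piecewise translations and simple amenable groups, \emph{Ann. of Math.} \textbf{178} (2013), 775--787.

\bibitem[KM]{KM} O. Kharlampovich and A. Myasnikov, Elementary theory of free non-abelian groups, \emph{J. Algebra} \textbf{302} (2006), 451--552.

\bibitem[KMS]{KMS} O. Kharlampovich, A. Myasnikov and M. Sohrabi, Rich groups, weak second-order logic, and applications, in \emph{Groups and Model Theory}, De Gruyter, 2021.

\bibitem[Kh]{Kh} A. Khelif, Bi-interpr\'etabilit\'e et structures QFA: \'etude de groupes r\'esolubles et des anneaux commutatifs, \emph{C. R. Math. Acad. Sci. Paris} \textbf{345} (2007), 59--61.

\bibitem[KKN]{KKN} S.-h. Kim, T. Koberda and J. de la Nuez Gonz\'alez, First order rigidity of homeomorphism groups of manifolds, \emph{Commun. Amer. Math. Soc.} (2025).

\bibitem[KN]{KN} T. Koberda and J. de la Nuez Gonz\'alez, Locally approximating groups of homeomorphisms of manifolds, preprint, 2024.

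\bibitem[L1]{L1} C. Lasserre, Polycyclic-by-finite groups and first-order sentences, \emph{J. Algebra} \textbf{396} (2013), 18--38.

\bibitem[L2]{L2} C. Lasserre, R. J. Thompson's groups $F$ and $T$ are bi-interpretable with the ring of the integers, \emph{J. Symb. Log.} \textbf{79} (2014), 693--711.

\bibitem[Ma]{Ma} H. Matui, Some remarks on topological full groups of Cantor minimal systems, \emph{Internat. J. Math.} \textbf{17} (2006), 231--251.

\bibitem[MN]{MN} A. Morozov and A. Nies, Finitely generated groups and first-order logic, \emph{J. London Math. Soc.} \textbf{71} (2005), 545--562.

\bibitem[N1]{N1} A. Nies, Separating classes of groups by first-order sentences, \emph{Internat. J. Algebra Comput.} \textbf{13} (2003), 287--302.

\bibitem[N2]{N2} A. Nies, Describing groups, \emph{Bull. Symbolic Logic} \textbf{13} (2007), 305--339.

\bibitem[NST]{NST} A. Nies, D. Segal and K. Tent, Finite axiomatizability for profinite groups, \emph{Proc. London Math. Soc.} \textbf{123} (2021), 597--635; arXiv:1907.02262.

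\bibitem[OS]{OS} F. Oger and G. Sabbagh, Quasi-finitely axiomatizable nilpotent groups, \emph{J. Group Theory} \textbf{9} (2006), 95--106.

\bibitem[R]{R} M. Rubin, On the reconstruction of topological spaces from their groups of homeomorphisms, \emph{Trans. Amer. Math. Soc.} \textbf{312} (1989), 487--538.

\bibitem[S]{S} D. Segal, On some relatively free pro-$p$ groups, arXiv:2505.04816.

\bibitem[ST]{ST} D. Segal and K. Tent, Defining $R$ and $G(R)$, \emph{J. Eur. Math. Soc.} \textbf{25} (2023), 3325--3358.

\bibitem[Se]{Se} Z. Sela, Diophantine geometry over groups. VI. The elementary theory of a free group, \emph{Geom. Funct. Anal.} \textbf{16} (2006), 707--730.

\bibitem[W]{W} J. S. Wilson, The first-order theory of branch groups, \emph{J. Aust. Math. Soc.} \textbf{102} (2017), 150--158.

\end{thebibliography}

\end{document}
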